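# Low-rank recovery without restricted isometry: Polynomial-time guarantees for ill-conditioned measurement operators

Claude

*Autonomous unpublished manuscript*

## Abstract

For a general measurement operator, known efficient methods for low-rank recovery need approximate isometry. If the operator has condition number $\kappa$ on $d\times d$ matrices of rank $R$, they recover rank $r$ only when $R\gtrsim\kappa r$. We show that this requirement disappears when the target is random. Fix $\epsilon>0$, and take any operator whose condition number on matrices of rank $rd^{\epsilon}$ is bounded by an arbitrary polynomial in $d$. We give a polynomial-time initialization from which factorized gradient descent converges geometrically to a target with a Gaussian factor. In quasi-polynomial time, rank $r\,\mathrm{polylog}(d)$ suffices. For an arbitrary factor with a Gaussian perturbation of relative size $\rho$, rank $rd^{1/2+\epsilon}/\rho^3$ suffices in polynomial time. As a consequence, $rd^{1+\epsilon}$ measurements recover a random target under Gaussian designs with any polynomially ill-conditioned covariance, and in phase retrieval with slightly perturbed adversarial vectors. The proofs rest on a smoothing inequality: padding the signal with known Gaussian columns turns any denoiser into one whose Jacobian reveals the tangent space at the target.

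## 1 Introduction

Many estimation problems ask for a $d\times d$ matrix of rank $r$, given $n\ll d^2$ linear measurements. A popular method is to write the matrix as $FF^\top$ and run gradient descent on $F$. Chen and Wainwright [6] gave general local conditions under which this method converges geometrically from a suitable starting point. They constructed the starting point separately for each model. For matrix regression, their guarantee assumes that the operator is a near-isometry on low-rank matrices.

Later work weakened this assumption but did not remove it. Suppose that the squared norm of the measurements lies between $\alpha$ and $\beta$ on unit matrices of rank at most $R$.

- Nuclear norm minimization [16] recovers every rank-$r$ matrix when $\beta/\alpha$ is below roughly $4R/r$, and this is sharp for that method [3].
- Regularized local search needs $R\gtrsim r\beta/\alpha$ [1].
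- The factorized landscape is benign when $\beta/\alpha$ is below roughly $2\sqrt{R/r}$ [13]. McRae [12] needs the upper bound only on a tangent space, with a ratio below about $1.42$.

Since $R\le d$, none of these results gives a subquadratic sample size once $\beta/\alpha$ exceeds $d$. Yet stable identifiability requires only $\alpha>0$. There is reason to think that the gap is real for worst-case targets. In the sparse analogue, the linear dependence on $\beta/\alpha$ is optimal under a small-set expansion hypothesis [11]; see also [22]. This leaves a basic question: *for a typical target, does efficient recovery need isometry, or is stable identifiability enough?*

We show that stable identifiability is enough, at the price of a small factor in the rank. The table gives the rank $R$ at which we require a condition number of at most $d^{c}$. Here $c$ and $\epsilon$ are arbitrary positive constants, and nothing else is assumed about the operator.

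| Target factor | Required rank $R$ | Running time |
|---|---|---|
| Gaussian | $r\,d^{\epsilon}$ | polynomial |
| Gaussian | $r\,\mathrm{polylog}(d)$ | quasi-polynomial |
| arbitrary, with a perturbation of relative size $\rho$ | $r\,d^{1/2+\epsilon}/\rho^3$ | polynomial |

To our knowledge, these are the first such guarantees for general operators.

The algorithm alternates between two tasks. If the tangent space at the target is approximately known, then a weighted trace penalty gives an accurate denoiser. Conversely, an accurate denoiser is nearly the identity on noiseless data, so its Jacobian should fix the tangent space. The converse fails as stated, because a small error can have a large derivative. We repair it by adding a known random matrix $ZZ^\top$ to the signal and averaging over $Z$. The denoiser cannot tell the added columns from the original ones, and this symmetry makes the averaged error smooth. Each round uses up a few added columns and improves the precision by a factor $d^{\Omega(\epsilon)}$.

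Let us place these ideas in context. The closest result in spirit is that of Chandrasekaran, Meka and Stavropoulos [5], who solve *sparse* regression for worst-case designs when the support is random. Barak et al. [2] invert certain quadratic maps by semidefinite programming, and conjecture that their attacks extend to wider classes.

Several of our ingredients have precedents:

- Our use of tangent spaces is a quantitative relative of Connelly's argument for generic global rigidity [7].
- Denoiser Jacobians have been observed to act as approximate projections [14], and we estimate them through Stein's identity [19].
- The smoothing inequality is a Funk–Hecke type computation, akin to maximal correlation bounds for partial sums [8].
- Reweighted trace penalties [9], slow-rate bounds for penalized least squares [17], and Gaussian noise splitting [10] are standard.

**Notation.** We write $\mathcal S^d$ for the symmetric $d\times d$ matrices, with the trace inner product. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for linear maps. For an orthogonal projector $\Pi$, we set $\Pi^\perp=I-\Pi$. The symbols $C,C_0,c$ denote universal positive constants. Running times count real arithmetic operations, eigendecompositions and Gaussian draws.

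## 2 Background

### 2.1 Matrix regression in the factorized formulation

The target is $M^*=F^*F^{*\top}$ with $F^*\in\mathbb R^{d\times r}$. Let $\sigma_1\ge\dots\ge\sigma_r$ be the singular values of $F^*$. We observe
$$y=\mathfrak X(M^*)+\xi,\qquad [\mathfrak X(M)]_i=\langle A_i,M\rangle,\quad i=1,\dots,n,$$
where the $A_i\in\mathcal S^d$ are known. The operator is fixed before $F^*$ is drawn, and we normalize it so that $\|\mathfrak X\|=1$.

Gradient descent on the loss $\frac14\|\mathfrak X(FF^\top)-y\|^2$ takes the form
$$F^{t+1}=F^t-\eta\,\mathfrak X^*\big(\mathfrak X(F^tF^{t\top})-y\big)F^t. \tag{1}$$
We measure error by $\mathrm d(F,F^*)=\min_O\|F-F^*O\|_F$, where $O$ ranges over the $r\times r$ orthogonal matrices.

### 2.2 Tangent spaces

For a matrix $F$ with $d$ rows, let $J_F$ be the Jacobian of the map $F\mapsto\mathfrak X(FF^\top)$:
$$J_F\Delta=\mathfrak X(F\Delta^\top+\Delta F^\top).$$
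For an orthogonal projector $\Pi$ on $\mathbb R^n$, define
$$B_i=\mathfrak X^*(\Pi^\perp e_i),\qquad W_\Pi=\sum_{i=1}^nB_i^2 .$$
Then
$$\|\Pi^\perp J_F\|_F^2=4\langle W_\Pi,FF^\top\rangle,\qquad 0\preceq W_\Pi\preceq dI. \tag{2}$$
The identity holds because $(\Pi^\perp J_F\Delta)_i=2\langle B_iF,\Delta\rangle$. The upper bound holds because, for a unit vector $u$,
$$u^\top W_\Pi u=\sum_{j=1}^d\big\|\Pi^\perp\mathfrak X\big(\tfrac12(e_ju^\top+ue_j^\top)\big)\big\|^2\le d.$$
Thus $\langle W_\Pi,M^*\rangle$ is small exactly when the range of $\Pi$ nearly contains the measured tangent space at $M^*$.

## 3 Main results

### 3.1 Conditions on the operator and the target

**Definition 1 (Restricted condition number).** Let $\kappa_R(\mathfrak X)$ be the smallest $\kappa$ such that
$$\|\mathfrak X(\Delta)\|^2\ge\|\mathfrak X\|^2\,\|\Delta\|_F^2/\kappa\qquad\text{for all }\Delta\in\mathcal S^d\text{ of rank at most }R.$$

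In the notation of the introduction, $\beta/\alpha\le\kappa_R\le d\beta/\alpha$. So the two notions of polynomial conditioning agree.

Call $h:\mathcal S^d\to\mathbb R$ a *test function* if it is continuously differentiable and both $h$ and $\nabla h$ grow at most polynomially. Let $Z\in\mathbb R^{d\times s}$ be a standard Gaussian matrix, independent of everything else, and write
$$\bar h(F)=\mathbb E_Z\,h(FF^\top+ZZ^\top).$$

**Definition 2 (Regular law).** Let $s\ge\max\{r,4\}$ be an integer, and let $\gamma\ge1$ and $q\ge d$. The law of $F^*$ is *$(s,\gamma,q)$-regular* if the following two conditions hold.

(i) $\mathbb E\|F^*\|_F^8\le q^4$ and $\mathbb E\,\sigma_r^{-2}\le1$.

(ii) There is a set $\mathcal G$ with $\mathbb P(F^*\notin\mathcal G)\le e^{-2d}$ such that, for every test function $h$,
$$\mathbb E\big[\|\nabla\bar h(F^*)\|_F^2\,\mathbf 1\{F^*\in\mathcal G\}\big]\le\gamma\;\mathbb E\,h(M^*+ZZ^\top)^2. \tag{3}$$

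The right side of (3) involves no derivative of $h$. Our algorithms use the parameters $(s,\gamma,q)$ but do not otherwise know the law of $F^*$.

### 3.2 Exact recovery under polynomial conditioning

The integer $T\ge1$ below is the number of rounds. It trades running time against rank.

**Theorem 1.** Let the law of $F^*$ be $(s,\gamma,q)$-regular, and let $\zeta\in(0,1)$. Suppose that $\kappa_R(\mathfrak X)\le\kappa$ for some
$$R\ \ge\ C\,T^8\Big(\frac{\kappa q}{\zeta}\Big)^{5/T}\,\frac{\log(2nd)}{\zeta}\,\Big(\frac{\gamma q}{d}+s\Big). \tag{4}$$
Let $\xi$ be any noise vector, possibly depending on $F^*$, with $\|\xi\|\le\frac1{200}\big(\zeta/(\kappa q)\big)^3$.

Then a randomized algorithm computes a matrix $F^0$ in expected time $(Tn\kappa q/\zeta)^{O(T)}$, with the following property. With probability at least $1-5\zeta$, we have $\sigma_r^2/\sigma_1^2\ge\zeta^2/q$, and the iterates (1) with step size $\eta=1/(64\|F^0\|^2)$ satisfy
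$$\mathrm d^2(F^t,F^*)\le\Big(1-\frac{\sigma_r^2}{400\,\kappa\,\sigma_1^2}\Big)^t\,\frac{\sigma_r^2}{16\kappa}+\frac{8\kappa\|\xi\|^2}{\sigma_r^2}\qquad\text{for all }t\ge0. \tag{5}$$

See Section 5.2 for the proof. In the noiseless case, (5) gives exact recovery at a geometric rate. The condition number enters the rank requirement only through $\kappa^{5/T}$, and every fixed $T$ gives polynomial time.

### 3.3 Learning the tangent space

Theorem 1 is derived from the following result, which places no condition on the operator.

**Theorem 2.** Let the law of $F^*$ be $(s,\gamma,q)$-regular. Let $y=\mathfrak X(M^*)+\sigma w$, where $w\sim N(0,I_n)$ is independent of $F^*$ and $\sigma>0$ is known. Set
$$\nu=\max\{1,q^2/\sigma^2\},\qquad N=C\,T^8\nu^{1/T}(\gamma q+ds)\log(2nd).$$
In expected time $(2Tnd\nu)^{O(T)}$, one can compute an orthogonal projector $\Pi$ and a vector $\hat y$ such that
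$$\mathbb E\operatorname{rank}\Pi\le N,\qquad \mathbb E\langle W_\Pi,M^*\rangle\le\frac{\sigma^2N^2}{d},\qquad \mathbb E\|\hat y-\mathfrak X(M^*)\|^2\le\sigma^2N .$$

See Section 5.1 for the proof.

### 3.4 The algorithm

Set
$$\delta=\frac1{8T},\qquad\Gamma=\frac{2\nu^{1/T}}{\delta^2},\qquad\theta=\sqrt{8\log(2nd)},\qquad S=\lceil C_0(Td)^4n^2\nu^2\rceil .$$
For $j=0,\dots,T$, set
$$\omega_j=\Gamma^{(T-j)/2}\sigma,\qquad N_j=e^{6\delta j}\,C_0T^6\,\Gamma\,(\gamma q+ds)\log(2nd).$$

We define randomized maps $f_0,\dots,f_T$ on $\mathbb R^n$. The map $f_j$ is designed for noise level $\omega_j$ and for a signal padded with $(T-j)s$ Gaussian columns. Put $f_0=0$. For $j\ge1$, compute $f_j(y)$ as follows, using fresh randomness in every call.

**Step 1 (Split).** Draw $g\sim N(0,I_n)$ and set
$$y_a=y+\omega_j\delta^{-1/2}g,\qquad y_b=y-\omega_j\delta^{1/2}g .$$
Let $\omega_a^2=(1+\delta^{-1})\omega_j^2$, $\ \omega_b^2=(1+\delta)\omega_j^2$ and $\tau^2=\omega_{j-1}^2-\omega_a^2$. Since $\Gamma\ge2/\delta^2$, we have $\tau^2\ge(1-\delta)\omega_{j-1}^2$.

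**Step 2 (Pad and differentiate).** Draw independent standard Gaussian $Z_\ell\in\mathbb R^{d\times s}$ and $g_\ell\in\mathbb R^n$ for $\ell\le S$. Form
$$u_\ell=f_{j-1}\big(y_a+\mathfrak X(Z_\ell Z_\ell^\top)+\tau g_\ell\big)-\mathfrak X(Z_\ell Z_\ell^\top),\qquad \widehat D=\frac1{S\tau}\sum_{\ell=1}^Su_\ell g_\ell^\top .$$

**Step 3 (Threshold).** Let $\Pi$ project onto the span of the right singular vectors of $I-\widehat D$ with singular value less than $\delta$.

**Step 4 (Fit).** For $i=1,2$, set $\Lambda_i=W_\Pi/\lambda_i+\lambda_iI$, where
$$\lambda_1=\frac{\omega_{j-1}}{\delta}\sqrt{\frac{\gamma N_{j-1}}{q}},\qquad\lambda_2=\frac{\omega_{j-1}}{\delta}\sqrt{\frac{N_{j-1}}{ds}} .$$
Write $p(M_1,M_2)=\langle\Lambda_1,M_1\rangle+\langle\Lambda_2,M_2\rangle$. Run projected gradient descent from zero on the convex problem
$$\min_{M_1,M_2\succeq0}\ \tfrac12\big\|\Pi^\perp\big(y_b-\mathfrak X(M_1+M_2)\big)\big\|^2+\theta\omega_b\,p(M_1,M_2), \tag{6}$$
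to additive accuracy $\omega_b^2$. Let $\widehat M$ be the sum of the two resulting matrices, and return
$$f_j(y)=\Pi y_b+\Pi^\perp\mathfrak X(\widehat M).$$

The outputs in Theorem 2 are $\hat y=f_T(y)$ and the projector $\Pi$ formed in that call. For Theorem 1, we take an eigenspace of $W_\Pi$ for its smallest eigenvalues and solve a least-squares problem on it, as described in Section 5.2.

## 4 Concrete results for specific models

Throughout this section, $\epsilon\in(0,1)$ and $c_0>0$ are fixed and $d$ is sufficiently large. By *recovery* we mean the conclusion (5), for noise as in Theorem 1.

### 4.1 Random low-rank matrices

**Corollary 1.** Let $r\le d/4$, and let $F^*$ have independent $N(0,1)$ entries.

(a) Suppose that $n\le d^{c_0}$ and $\kappa_R(\mathfrak X)\le d^{c_0}$ for some $R\ge rd^\epsilon$. Then recovery is possible in polynomial time, with probability $1-O(d^{-\epsilon/2})$.

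(b) Suppose that $\kappa_R(\mathfrak X)\le\kappa$ for some $R\ge Cr\log^8(\kappa d/\zeta)\log(2nd)/\zeta$. Then recovery is possible in time $\exp\big(O(\log^2(n\kappa d/\zeta))\big)$, with probability at least $1-5\zeta$.

See Section 6.1 for the proof. The matrix regression result in [6] requires a restricted isometry constant below $1/12$, and the results in [1, 3] allow $\beta/\alpha=O(R/r)$. Those guarantees hold for every target. For a random target, part (a) allows any polynomial in $d$, and part (b) allows $\kappa$ to be exponential in a power of $R/r$.

### 4.2 Perturbations of arbitrary matrices

We next turn to smoothed analysis in the sense of Spielman and Teng [18]. Let
$$F^*=F_0+\sqrt2\,H,$$
where $H$ is standard Gaussian and $F_0$ is an arbitrary unknown matrix with columns of length at most $\sqrt d/\rho$. The parameter $\rho\in(0,1]$ measures the relative size of the perturbation.

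**Corollary 2.** Let $r\le\rho^3\sqrt d/4$. Suppose that $n\le d^{c_0}$ and $\kappa_R(\mathfrak X)\le d^{c_0}$ for some $R\ge rd^{1/2+\epsilon}/\rho^3$. Then, for every $F_0$, recovery is possible in polynomial time, with probability $1-O(d^{-\epsilon/2})$.

See Section 6.2 for the proof. Both the operator and $F_0$ may be chosen by an adversary. For fixed $r$, the required rank is polynomially smaller than $d$ whenever $\rho\ge d^{-1/6+\epsilon}$.

### 4.3 Correlated and adversarial designs

Polynomial conditioning follows from weak anti-concentration alone. Suppose that $A_1,\dots,A_n$ are independent of each other and of $F^*$. Suppose also that, before normalization, for some $a,b>0$ and a fixed $\pi>0$,
$$\mathbb P\big(|\langle A_i,\Delta\rangle|\ge a\|\Delta\|_F\big)\ge\pi\ \text{ for all }\Delta\in\mathcal S^d,\qquad\mathbb E\|A_i\|_F^2\le b^2,\qquad b/a\le d^{c_0}. \tag{7}$$

**Corollary 3.** Under (7), recovery is possible in polynomial time, with probability $1-O(d^{-\epsilon/4})$, in each of the following cases:

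- the model of Corollary 1, when $n\ge rd^{1+\epsilon}$;
- the model of Corollary 2, when $n\ge rd^{3/2+\epsilon}/\rho^3$.

Condition (7) holds, after adjusting $c_0$, in the following examples.

(a) *Correlated Gaussian design.* The $A_i$ are centered Gaussian elements of $\mathcal S^d$, with any covariance operator of polynomial condition number.

(b) *Perturbed phase retrieval and quadratic sensing.* $A_i=a_ia_i^\top$ with $a_i=a_i^0+\varrho g_i$. Here the $a_i^0$ are arbitrary unit vectors, the $g_i$ are standard Gaussian, and $d^{-c_0}\le\varrho\le1$.

See Section 6.3 for the proof. In example (a), the sample size in the standard analysis of the nuclear norm estimator grows linearly with a condition number of the covariance [15]. Here that condition number affects only the running time and the tolerated noise. For a Gaussian factor, the sample size is within a factor $O(d^\epsilon)$ of the number of degrees of freedom.

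## 5 Proofs of general theorems

### 5.1 Proof of Theorem 2

If $s>d$ or $\log\nu>d$, then $N\ge d^2$, because $T\nu^{1/T}\ge\log\nu$. In that case, let $\Pi$ project onto the range of $\mathfrak X$ and set $\hat y=\Pi y$. We may therefore assume that $s\le d$ and $\nu\le e^d$.

We need two lemmas. The first is the smoothing inequality; its part (b) is used only in Section 6.2.

**Lemma 1.** Let $s\ge4$, and let $h$ be a test function.

(a) If $F\in\mathbb R^{d\times m}$ is standard Gaussian, then
$$\mathbb E\|\nabla\bar h(F)\|_F^2\le\frac{2m}{s+1}\,\mathbb E\,h(FF^\top+ZZ^\top)^2 .$$

(b) If $x\sim N(\mu,I_d)$ with $\mu\ne0$, and $P_\mu^\perp$ projects onto the orthogonal complement of $\mu$, then
$$\mathbb E\left[\frac{\|P_\mu^\perp\nabla\bar h(x)\|^2}{1+\|x\|^2/(s-2)}\right]\le4\,\mathbb E\,h(xx^\top+ZZ^\top)^2 .$$

See Appendix A for the proof.

**Lemma 2.** Fix $\Pi$ and $M_1,M_2\succeq0$. Let $M=M_1+M_2$ and $y_b=\mathfrak X(M)+\omega_bw$, with $w\sim N(0,I_n)$. Then the output of (6) satisfies
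$$\mathbb E\|\Pi^\perp\mathfrak X(\widehat M-M)\|^2\le4\theta\omega_b\,p(M_1,M_2)+8\omega_b^2 .$$

See Section 5.1.1 for the proof.

Let $Y_j\in\mathbb R^{d\times(T-j)s}$ be standard Gaussian and independent of $F^*$, and put $M^{(j)}=M^*+Y_jY_j^\top$. We prove by induction on $j$ that
$$\mathbb E\big\|f_j\big(\mathfrak X(M^{(j)})+\omega_jw\big)-\mathfrak X(M^{(j)})\big\|^2\le\omega_j^2N_j. \tag{8}$$

**Base case.** We have $\omega_0^2\ge\nu\sigma^2\ge q^2$. Since $s\le d\le q$,
$$\mathbb E\|M^{(0)}\|_F^2\le2q^2+6(dTs)^2\le q^2N_0 .$$
Hence (8) holds for $f_0=0$.

**Set-up for the induction step.** Assume (8) for $j-1$. Write $Y=Y_j$, $F=[F^*,Y]$ and $\bar N=N_{j-1}$. Step 1 produces
$$y_a=\mathfrak X(M^{(j)})+\omega_aw_a,\qquad y_b=\mathfrak X(M^{(j)})+\omega_bw_b .$$
The vectors $w_a,w_b$ are standard Gaussian and uncorrelated, hence independent. In particular, $\Pi$ and $F$ are jointly independent of $w_b$.

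The objective in (6) at the output is no larger than its value at zero. Therefore
$$\|f_j(y)\|\le2\|y_b\|. \tag{9}$$
The same bound holds at every level. It follows that the Gaussian average
$$\bar f(v)=\mathbb E\big[f_{j-1}\big(v+\mathfrak X(ZZ^\top)+\tau g\big)-\mathfrak X(ZZ^\top)\big]$$
is smooth, and that it and its derivative grow at most linearly. Here the expectation includes the internal randomness of $f_{j-1}$.

Let $D=\nabla\bar f(y_a)$. Gaussian integration by parts gives $D=\mathbb E[\widehat D\mid F,y_a]$. Each call to $f_{j-1}$ in Step 2 receives an input with exactly the law in (8) for level $j-1$. Let
$$e=u_1-\mathfrak X(M^{(j)})$$
be the error of the first call, so that $\mathbb E\|e\|^2\le\omega_{j-1}^2\bar N$.

**The Jacobian is small.** Since $g_1$ is centered, $D=\tau^{-1}\mathbb E[e\,g_1^\top\mid F,y_a]$. Bessel's inequality gives
$$\mathbb E\|D\|_F^2\le\frac{\mathbb E\|e\|^2}{\tau^2}\le\frac{\bar N}{1-\delta}. \tag{10}$$

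**The Jacobian nearly fixes the tangent space.** Condition on $w_a$, and define
$$h(M)=\mathbb E\,f_{j-1}\big(\mathfrak X(M)+\omega_aw_a+\tau g\big)-\mathfrak X(M),$$
where the expectation is over $g$ and the internal randomness of $f_{j-1}$. The coordinates of $h$ are test functions. Moreover,
$$\bar h(F)=\bar f\big(\mathfrak X(FF^\top)+\omega_aw_a\big)-\mathfrak X(FF^\top),\qquad\text{so}\qquad\nabla\bar h(F)=(D-I)J_F .$$
By Jensen's inequality, $\mathbb E\|h(FF^\top+ZZ^\top)\|^2\le\mathbb E\|e\|^2$.

Apply (3) conditionally on $Y$, and Lemma 1(a) conditionally on $F^*$. Sum over the coordinates of $h$ and average over $w_a$. This gives
$$\mathbb E\big[\|(I-D)J_{F^*}\|_F^2\,\mathbf 1_{\mathcal G}\big]\le\gamma\,\omega_{j-1}^2\bar N,\qquad\mathbb E\|(I-D)J_Y\|_F^2\le2T\omega_{j-1}^2\bar N. \tag{11}$$

**Sampling error.** Let $Q=q+dTs$. By (9) and Definition 2(i),
$$(\mathbb E\|u_1\|^4)^{1/2}\le C(Q^2+n\omega_{j-1}^2),\qquad(\mathbb E\|J_F\|^8)^{1/4}\le CQ .$$
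Also $Q/\sigma^2\le Q^2/\sigma^2\le4T^2d^2\nu$. Hölder's inequality and the choice of $S$ now give
$$\mathbb E\|\widehat D-D\|_F^2\le\frac{\mathbb E\|u_1\|^2\|g_1\|^2}{S\tau^2}\le1,\qquad\mathbb E\|(\widehat D-D)J_F\|_F^2\le\frac{\mathbb E\|u_1\|^2\|J_F^\top g_1\|^2}{S\tau^2}\le\omega_{j-1}^2 .$$
Because $\widehat D$ is conditionally unbiased, replacing $D$ by $\widehat D$ adds at most $1$ to the bound (10), and at most $\omega_{j-1}^2$ to each bound in (11).

**The projector.** Every unit vector $v$ in the range of $\Pi$ has $\|\widehat Dv\|\ge1-\delta$. Hence
$$\mathbb E\operatorname{rank}\Pi\le\frac{\mathbb E\|\widehat D\|_F^2}{(1-\delta)^2}\le\frac{\bar N}{(1-\delta)^3}+\frac1{(1-\delta)^2}. \tag{12}$$

By the definition of $\Pi$, we have $\|\Pi^\perp J\|_F\le\|(I-\widehat D)J\|_F/\delta$ for every matrix $J$. Outside $\mathcal G$ we instead use $W_\Pi\preceq dI$, which gives
$$\mathbb E\big[\langle W_\Pi,M^*\rangle\mathbf 1_{\mathcal G^c}\big]\le dq\,e^{-d}\le q^2/\nu\le\sigma^2 .$$
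Combining these facts with (2) and (11), we obtain
$$\mathbb E\langle W_\Pi,M^*\rangle\le\frac{\gamma\,\omega_{j-1}^2\bar N}{\delta^2},\qquad\mathbb E\langle W_\Pi,YY^\top\rangle\le\frac{T\omega_{j-1}^2\bar N}{\delta^2}. \tag{13}$$

**Completing the induction.** Let $N_*=\gamma q+ds$. We have $\mathbb E\operatorname{tr}M^*\le q$ and $\mathbb E\operatorname{tr}YY^\top\le dTs$. With (13) and the choices of $\lambda_1,\lambda_2$, this yields
$$\mathbb E\,p(M^*,YY^\top)\le\frac{2\omega_{j-1}\sqrt{\bar N}}{\delta}\big(\sqrt{\gamma q}+T\sqrt{ds}\big)\le\frac{3T\omega_{j-1}}{\delta}\sqrt{\bar NN_*} .$$

The error of $f_j$ is the orthogonal sum of $\omega_b\Pi w_b$ and $\Pi^\perp\mathfrak X(\widehat M-M^{(j)})$. Bound the first term by (12), and the second by Lemma 2 applied conditionally on $(F,\Pi)$. Since $(1+\delta)/(1-\delta)^3\le e^{5\delta}$, the left side of (8) is at most
$$\omega_j^2\Big(e^{5\delta}\bar N+12+\frac{13\,\theta T}{\delta}\sqrt{\Gamma\bar NN_*}\Big).$$
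If $C_0$ is large enough, then $\bar N\ge N_0$ implies that the last two terms in parentheses sum to at most $\delta\bar N$. The whole expression is then at most $\omega_j^2e^{6\delta}\bar N=\omega_j^2N_j$. This proves (8).

Now take $j=T$. Then $M^{(T)}=M^*$, $\omega_T=\sigma$ and $N_T\le N$. The three claims follow from (12), (13) and (8). For the second claim we use $\gamma\Gamma/\delta^2\le N/d$.

**Running time.** A call to $f_j$ makes $S$ calls to $f_{j-1}$ and solves (6) once. The objective in (6) has a $2$-Lipschitz gradient. Since $\lambda_1,\lambda_2\ge\sigma$, its minimizers have total trace at most $\|y_b\|^2/(2\theta\omega_b\sigma)$. Therefore $\lceil\|y_b\|^4/(\omega_b^4\sigma^2)\rceil$ projected gradient steps of size $1/2$ suffice, and these steps never increase the objective. The expected number of steps is polynomial in $(T,n,d,\nu)$. The total expected time is thus $(2Tnd\nu)^{O(T)}$. ∎

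#### 5.1.1 Proof of Lemma 2

Let $\Xi=\mathfrak X^*(\Pi^\perp w)=\sum_iw_iB_i$. For $\Lambda=W_\Pi/\lambda+\lambda I$, we have
$$\sum_iB_i\Lambda^{-1}B_i\preceq W_\Pi/\lambda\preceq\Lambda .$$
So the matrices $C_i=\Lambda^{-1/2}B_i\Lambda^{-1/2}$ satisfy $\sum_iC_i^2\preceq I$.

The bound for matrix Gaussian series [20] states that $\mathbb P(\|\sum_iw_iC_i\|\ge\theta)\le2de^{-\theta^2/2}$ in this situation. Hence the event
$$\mathcal E=\{-\theta\Lambda_i\preceq\Xi\preceq\theta\Lambda_i\text{ for }i=1,2\}$$
fails with probability at most $4de^{-\theta^2/2}$.

Write $v=\Pi^\perp\mathfrak X(\widehat M-M)$. Let $\hat p$ and $p$ be the penalties of the output and of $(M_1,M_2)$. Comparing the two objective values gives
$$\tfrac12\|v-\omega_b\Pi^\perp w\|^2+\theta\omega_b\hat p\le\tfrac12\omega_b^2\|\Pi^\perp w\|^2+\theta\omega_bp+\omega_b^2. \tag{14}$$

On $\mathcal E$, we have $\langle v,w\rangle=\langle\Xi,\widehat M-M\rangle\le\theta(\hat p+p)$. Then (14) yields $\|v\|^2\le4\theta\omega_bp+2\omega_b^2$.

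On any outcome, (14) and the triangle inequality yield $\|v\|^2\le4\theta\omega_bp+4\omega_b^2+4\omega_b^2\|w\|^2$.

Finally, by the Cauchy–Schwarz inequality,
$$\mathbb E\big[\|w\|^2\mathbf 1_{\mathcal E^c}\big]\le\sqrt3\,n\cdot2\sqrt d\,e^{-\theta^2/4}\le1 .$$
Combining the two cases proves the lemma. ∎

### 5.2 Proof of Theorem 1

The next lemma says that, for a restrictedly injective operator, a projector of small rank cannot contain the tangent directions of a large subspace.

**Lemma 3.** Suppose that $k\le d$, $\kappa_{2k}(\mathfrak X)\le\kappa$ and $\operatorname{rank}\Pi\le dk/4$. Then the $k$-th smallest eigenvalue of $W_\Pi$ is at least $d/(8\kappa)$.

*Proof.* Let $V\in\mathbb R^{d\times k}$ hold orthonormal eigenvectors for the $k$ smallest eigenvalues, and let $\lambda$ be the largest of these eigenvalues. The space
$$\mathcal T=\{VU^\top+UV^\top:U\in\mathbb R^{d\times k}\}$$
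has dimension $dk-\binom k2\ge dk/2$, and its elements have rank at most $2k$.

The subspace of $\mathcal T$ on which $\Pi\mathfrak X$ vanishes has dimension at least $dk/4$. Let $(E_\ell)$ be an orthonormal basis of this subspace, and let $P_{\mathcal T}$ be the projector onto $\mathcal T$. Then
$$\frac{dk}{4\kappa}\le\sum_\ell\|\Pi^\perp\mathfrak X(E_\ell)\|^2\le\sum_i\|P_{\mathcal T}B_i\|_F^2\le2\sum_i\|B_iV\|_F^2\le2k\lambda .\qquad∎$$

We also need local convergence for an arbitrary $\kappa$. The argument is of the type used in [6, 21].

**Lemma 4.** Suppose that $\kappa_{2r}(\mathfrak X)\le\kappa$, $\ \mathrm d(F^0,F^*)\le\sigma_r/(4\sqrt\kappa)$ and $\|\xi\|\le\sigma_r^2/(12\kappa)$. Then (5) holds.

See Appendix B for the proof.

**Locating the column space.** Set
$$\sigma=\frac{\zeta^2}{200\,\kappa^{3/2}d\sqrt q}.$$
Then $\|\xi\|\le\zeta\sigma$ and $\nu\le C(\kappa q/\zeta)^5$. Run the algorithm of Theorem 2 on $y+\sigma w$, where $w$ is a fresh standard Gaussian vector. Given $(F^*,\xi)$, this input is within total variation distance $\|\xi\|/(2\sigma)\le\zeta$ of $\mathfrak X(M^*)+\sigma w$.

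By Markov's inequality, the following all hold with probability at least $1-5\zeta$:
$$\operatorname{rank}\Pi\le\frac N\zeta,\qquad\langle W_\Pi,M^*\rangle\le\frac{\sigma^2N^2}{\zeta d},\qquad\sigma_1^2\le\frac q\zeta,\qquad\sigma_r^2\ge\zeta .$$
We work on this event.

Let $k=\min\{d,\lceil4N/(\zeta d)\rceil\}$. Condition (4) ensures that $R\ge2\max\{k,r\}$. Let $P$ project onto the span of $k$ orthonormal eigenvectors of $W_\Pi$ for its smallest eigenvalues.

If $k=d$, then $P^\perp F^*=0$. Otherwise $N\le d^2$ and $\operatorname{rank}\Pi\le dk/4$, so Lemma 3 gives
$$\|P^\perp F^*\|_F^2\le\frac{8\kappa}{d}\langle W_\Pi,M^*\rangle\le\frac{8\kappa\sigma^2d^2}{\zeta}.$$
In either case,
$$\varepsilon:=4\sigma_1\|P^\perp F^*\|_F+\|\xi\|\le\frac{(4\sqrt8+1)\zeta}{200\kappa}\le\frac{\sigma_r^2}{12\kappa}. \tag{15}$$

**Computing the initial point.** Let $\widetilde M$ minimize $\|y-\mathfrak X(M)\|$ over the linear space $\{M\in\mathcal S^d:M=PMP\}$. The elements of this space have rank at most $k$.

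The vector $\mathfrak X(\widetilde M-PM^*P)$ is an orthogonal projection of $\mathfrak X(M^*-PM^*P)+\xi$. Also $\|M^*-PM^*P\|_F\le2\sigma_1\|P^\perp F^*\|_F$. Definition 1 and the triangle inequality therefore give $\|\widetilde M-M^*\|_F\le\sqrt\kappa\,\varepsilon$.

Let $F^0F^{0\top}$ be a nearest positive semidefinite matrix of rank at most $r$ to $\widetilde M$. Then $\|F^0F^{0\top}-M^*\|_F\le2\sqrt\kappa\,\varepsilon$. By [21, Lemma 5.4], every $F\in\mathbb R^{d\times r}$ satisfies
$$\mathrm d^2(F,F^*)\le\frac{\|FF^\top-M^*\|_F^2}{2(\sqrt2-1)\sigma_r^2}.$$
With (15), we conclude that
$$\mathrm d(F^0,F^*)\le\frac{3\sqrt\kappa\,\varepsilon}{\sigma_r}\le\frac{\sigma_r}{4\sqrt\kappa}.$$

Lemma 4 now yields (5). The running time is bounded as in Section 5.1, since adding $\xi$ changes the norm of each input by at most $\sigma$. ∎

## 6 Proofs of corollaries

We first check the bound on $\mathbb E\,\sigma_r^{-2}$ in both models. The negative second moment identity states that
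$$\sum_{i=1}^r\sigma_i^{-2}=\sum_{i=1}^r\mathrm{dist}_i^{-2},$$
where $\mathrm{dist}_i$ is the distance from the $i$-th column of $F^*$ to the span of the others. In both models, $\mathrm{dist}_i^2$ stochastically dominates a $\chi^2_{d-r+1}$ variable. Since $r\le d/4$, we get $\mathbb E\,\sigma_r^{-2}\le r/(d-r-1)\le1$.

### 6.1 Proof of Corollary 1

By Lemma 1(a), the Gaussian law is $(r+3,\,2,\,3dr)$-regular, with $\mathcal G=\mathbb R^{d\times r}$. Condition (4) therefore follows from
$$R\ge C\,T^8\,r\,(\kappa d/\zeta)^{10/T}\log(2nd)/\zeta .$$
For part (a), take $\zeta=d^{-\epsilon/2}$ and let $T$ be a large constant depending on $(\epsilon,c_0)$. For part (b), take $T=\lceil\log(\kappa d/\zeta)\rceil$. ∎

### 6.2 Proof of Corollary 2

Let $L=\sqrt d/\rho$. Definition 2(i) holds with $q=CrL^2$. Let $\mathcal G$ be the set on which every column of $H$ has length at most $4\sqrt d$. Its complement has probability at most $re^{-9d/2}\le e^{-2d}$.

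To verify (3), consider one column $x$ of $F^*$, with mean $x_0$, and condition on the other columns. Write $\nabla_x\bar h$ for the gradient with respect to this column.

Lemma 1(b) controls every direction of the gradient except that of the mean. We remove this exception by making the mean random. Write
$$x=\mu+g_2,\qquad\mu=x_0+g_1,$$
with $g_1,g_2$ independent standard Gaussian vectors. On $\mathcal G$ we have $\|x\|\le7L$. Applying Lemma 1(b) conditionally on $\mu$ gives
$$\mathbb E\big[\|P_\mu^\perp\nabla_x\bar h\|^2\,\mathbf 1_{\mathcal G}\big]\le C(1+L^2/s)\,\mathbb E\,h^2. \tag{16}$$

Given $x$, the vector $\mu$ has law $N\big(\tfrac12(x+x_0),\tfrac12I\big)$. On $\mathcal G$, its mean has length at most $4L$. For any unit vector $v$, the Cauchy–Schwarz inequality gives
$$\mathbb E\big[\|P_\mu^\perp v\|^2\mid x\big]=\mathbb E\left[\frac{\|P_v^\perp\mu\|^2}{\|\mu\|^2}\,\Big|\,x\right]\ge\frac{\big(\mathbb E[\|P_v^\perp\mu\|\mid x]\big)^2}{\mathbb E[\|\mu\|^2\mid x]}\ge\frac{cd}{17L^2}=\frac{c\rho^2}{17}.$$

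The gradient $\nabla_x\bar h$ and the event $\mathcal G$ depend on $F^*$ but not on how $x$ was split. So we may remove $P_\mu^\perp$ from (16) at the cost of a factor $C/\rho^2$. Summing over the $r$ columns proves (3) with
$$\gamma=Cr\rho^{-2}(1+L^2/s).$$

Choose $s=\lceil4r\sqrt d/\rho^3\rceil$. Since $r\le\rho^3\sqrt d/4$, we obtain
$$\frac{\gamma q}{d}+s\le\frac{Cr\sqrt d}{\rho^3},\qquad q\le Cd^2 .$$
Apply Theorem 1 with $\zeta=d^{-\epsilon/2}$ and a large constant $T$. ∎

### 6.3 Proof of Corollary 3

Let $R=\lceil rd^{\epsilon/2}\rceil$ in the first model, and $R=\lceil rd^{1/2+\epsilon/2}/\rho^3\rceil$ in the second. We may discard measurements so that $n\le d^4$.

With probability at least $1-1/d$, the unnormalized operator satisfies $\|\mathfrak X\|^2\le\sum_i\|A_i\|_F^2\le ndb^2$. For a fixed unit matrix $\Delta$, a Chernoff bound gives $\|\mathfrak X(\Delta)\|\ge a\sqrt{\pi n/2}$, except with probability $e^{-\pi n/8}$.

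The unit symmetric matrices of rank at most $R$ have an $\eta_0$-net of size at most $(C/\eta_0)^{3dR}$ [4, Lemma 3.1]. Take $\eta_0=(a/b)\sqrt{\pi/(8d)}$. Since $n\ge dR\cdot d^{\epsilon/2}/2$, a union bound over the net succeeds with probability at least $1-e^{-\pi n/16}$. On these events, every unit $\Delta$ of rank at most $R$ satisfies $\|\mathfrak X(\Delta)\|\ge a\sqrt{\pi n/8}$. Therefore
$$\kappa_R(\mathfrak X)\le\frac{8db^2}{\pi a^2},$$
which is polynomial in $d$. Now apply Corollary 1(a) or Corollary 2 with $\epsilon/2$ in place of $\epsilon$.

It remains to check the examples. In (a), let $\lambda_{\min}$ and $\lambda_{\max}$ be the extreme eigenvalues of the covariance. Take $a=\sqrt{\lambda_{\min}}/2$, $\pi=1/2$ and $b=d\sqrt{\lambda_{\max}}$.

In (b), the variable $X=a_i^\top\Delta a_i$ is a quadratic polynomial in $g_i$ with $\mathbb EX^2\ge2\varrho^4\|\Delta\|_F^2$. Gaussian hypercontractivity gives $\mathbb EX^4\le81(\mathbb EX^2)^2$. The Paley–Zygmund inequality then gives (7) with $a=\varrho^2$, $\pi=1/324$ and $b=Cd$. ∎

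## 7 Discussion

We have shown that, for random and for perturbed targets, efficient low-rank recovery does not need an operator that is close to an isometry. Polynomial conditioning at a somewhat larger rank is enough, and ordinary gradient descent completes the recovery.

The results have several limits.

- The exponent in the running time grows as $\epsilon$ decreases, so the initialization is not a practical algorithm. We reach a polylogarithmic rank overhead only in quasi-polynomial time.
- We do not know whether the factor $\sqrt d$ in Corollary 2 is necessary.
- Theorem 1 tolerates only inverse-polynomial noise, whereas Theorem 2 holds at every noise level.
- Theorem 1 needs injectivity on all matrices of rank $R$, which excludes matrix completion. Theorem 2 does apply to every sampling pattern. It would be interesting to obtain exact recovery from identifiability of generic matrices alone.

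## Appendix A: Proof of Lemma 1

We begin with a general inequality. Let $U$ be a standard Gaussian matrix with $s+1$ columns, and let $\mathcal O$ be a closed subgroup of the orthogonal group $O(s+1)$. Let $u(U)$ be continuously differentiable, with $u$ and $\nabla u$ of polynomial growth, and suppose that $u(UO)=u(U)$ for all $O\in\mathcal O$.

Put $\bar u(x)=\mathbb E[u(U)\mid Ue_1=x]$. Let $\chi=O_{11}$, where $O$ is Haar distributed on $\mathcal O$. We claim that
$$\mathbb E\|\nabla\bar u\|^2\le K\,\mathbb E u^2,\qquad\text{where }K=\sup_{\ell\ge1}\ \ell\,\mathbb E\chi^\ell. \tag{17}$$

Let $\bar u=\sum_\ell\bar u_\ell$ be the Hermite expansion, so that $\mathbb E\|\nabla\bar u\|^2=\sum_\ell\ell\,\mathbb E\bar u_\ell^2$. For a finite $m$, set
$$\phi=\sum_{\ell\le m}\ell\,\bar u_\ell,\qquad A=\sum_{\ell\le m}\ell\,\mathbb E\bar u_\ell^2=\mathbb E\big[u(U)\phi(Ue_1)\big].$$
Both $u$ and the law of $U$ are invariant under $\mathcal O$. Hence $A=\mathbb E[u(U)\Psi(U)]$, where $\Psi(U)=\mathbb E_O\,\phi(UOe_1)$.

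For fixed $O$ and $O'$, the vectors $UOe_1$ and $UO'e_1$ are standard Gaussian with correlation $(O^\top O')_{11}$. Mehler's formula gives
$$\mathbb E\Psi^2=\sum_{\ell\le m}\ell^2\,\mathbb E\chi^\ell\;\mathbb E\bar u_\ell^2\le KA .$$
By the Cauchy–Schwarz inequality, $A^2\le KA\,\mathbb Eu^2$. Letting $m\to\infty$ proves (17).

**Proof of (a).** Fix a column $x$ of $F$ and condition on the others. Apply (17) with $U=[x,Z]$ and $\mathcal O=O(s+1)$. Here $\chi$ is a coordinate of a uniform point on the unit sphere in $\mathbb R^{s+1}$. Its odd moments vanish, and
$$k_j:=2j\,\mathbb E\chi^{2j}=2j\prod_{i=0}^{j-1}\frac{2i+1}{s+1+2i}.$$
For $s\ge3$ we have
$$\frac{k_{j+1}}{k_j}=\frac{(j+1)(2j+1)}{j(s+1+2j)}\le1 .$$
So $K=k_1=2/(s+1)$. Summing over the columns of $F$ proves (a).

**Proof of (b).** Choose coordinates in which $\mu$ lies along the first axis. Write the first row of $[x,Z]$ as $z=(z_0,z')$, with $z_0\in\mathbb R$ and $z'\sim N(0,I_s)$. The remaining rows form a standard Gaussian matrix $U$ that is independent of $z$.

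Given $z$, the function $u_z(U)=h(xx^\top+ZZ^\top)$ is invariant under the stabilizer $\mathcal O$ of $z$. Let $\vartheta=\|z'\|^2/\|z\|^2$. Decomposing $e_1$ along $z$ and its orthogonal complement gives
$$\chi=1-\vartheta+\vartheta\psi,$$
where $\psi$ is a coordinate of a uniform point on the unit sphere in $\mathbb R^s$. For every $\ell\ge1$,
$$\ell|\chi|^\ell\le\frac1{1-|\chi|}\le\frac1{\vartheta(1-|\psi|)}\le\frac2{\vartheta(1-\psi^2)} .$$
The variable $1-\psi^2$ has the law $\mathrm{Beta}\big(\frac{s-1}2,\frac12\big)$, so $\mathbb E(1-\psi^2)^{-1}=\frac{s-2}{s-3}\le2$. Hence $K\le4/\vartheta$, and (17) gives
$$\vartheta\;\mathbb E\big[\|\nabla\bar u_z\|^2\mid z\big]\le4\,\mathbb E[h^2\mid z].$$

The vector $P_\mu^\perp\nabla\bar h(x)$ is the average of $\nabla\bar u_z$ over $z'$. Also $\mathbb E[\vartheta^{-1}\mid z_0]=1+z_0^2/(s-2)$. The Cauchy–Schwarz inequality in $z'$ therefore yields
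$$\mathbb E\big[\|P_\mu^\perp\nabla\bar h(x)\|^2\mid z_0\big]\le4\Big(1+\frac{z_0^2}{s-2}\Big)\mathbb E[h^2\mid z_0].$$
Divide by the factor in parentheses, use $z_0^2\le\|x\|^2$, and take expectations. ∎

## Appendix B: Proof of Lemma 4

Suppose that $\mathrm d(F,F^*)\le\sigma_r/(4\sqrt\kappa)$. Rotate $F^*$ so that it attains this distance, and put $\Delta=F-F^*$. Then $F^{*\top}\Delta$ is symmetric, which implies
$$\|F^*\Delta^\top+\Delta F^{*\top}\|_F^2\ge2\sigma_r^2\|\Delta\|_F^2 .$$
Hence $E=FF^\top-M^*$ satisfies $\|E\|_F\ge(\sqrt2-\tfrac14)\sigma_r\|\Delta\|_F\ge\sigma_r\|\Delta\|_F$.

Write $\mathsf a=\|\mathfrak X(E)\|$ and $\mathsf b=\|\xi\|$. Since $E$ has rank at most $2r$,
$$\mathsf a\ge\sigma_r\|\Delta\|_F/\sqrt\kappa\ge4\|\Delta\|_F^2 .$$

Let $\nabla=\mathfrak X^*(\mathfrak X(E)-\xi)F$ be the gradient at $F$. Using $F\Delta^\top+\Delta F^\top=E+\Delta\Delta^\top$, we find
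$$2\langle\nabla,\Delta\rangle=\big\langle\mathfrak X(E)-\xi,\ \mathfrak X(E+\Delta\Delta^\top)\big\rangle\ge\tfrac34\mathsf a^2-\tfrac54\mathsf a\mathsf b\ge\tfrac12\mathsf a^2-\tfrac{25}{16}\mathsf b^2 .$$
Since $\|F\|\le\frac54\sigma_1$, we also have $\|\nabla\|_F^2\le\frac{25}8\sigma_1^2(\mathsf a^2+\mathsf b^2)$.

The step size satisfies $1/100\le\eta\sigma_1^2\le1/36$, because $\frac34\sigma_1\le\|F^0\|\le\frac54\sigma_1$. Therefore
$$\|\Delta-\eta\nabla\|_F^2\le\|\Delta\|_F^2-\frac{\eta\mathsf a^2}4+2\eta\mathsf b^2\le\Big(1-\frac{\eta\sigma_r^2}{4\kappa}\Big)\|\Delta\|_F^2+2\eta\mathsf b^2 .$$

The assumption on $\xi$ gives $8\kappa\mathsf b^2/\sigma_r^2\le\sigma_r^2/(16\kappa)$. So the next iterate stays in the same ball, and iterating the last display proves (5). ∎
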